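# The satisfiability threshold for random polynomial equations on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n\sim\alpha d$ independent, rotationally invariant Gaussian polynomial equations on the unit sphere of $\mathbb R^d$. Montanari and Subag conjectured that the existence of a real solution has a sharp threshold in $\alpha$. We prove this for every covariance, and we compute the threshold and the limiting least-squares error. The method extends the duality of Jagannath and Tobasco between spherical spin glasses and an obstacle problem. Here the obstacle depends on the unknown. Solving this problem gives explicit thresholds in degree $2$ and in every degree $p\ge5$.

## 1. Introduction

Let $\xi(t)=\sum_{k\ge0}\xi_kt^k$ be nonconstant, with $\xi_k\ge0$ and radius of convergence greater than $1$. With independent standard Gaussian coefficients, set

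$$F_i(x)=\sum_{k\ge0}\sqrt{\xi_k}\sum_{j_1,\dots,j_k=1}^dG^{(k)}_{i,j_1\dots j_k}x_{j_1}\cdots x_{j_k},\qquad F=(F_1,\dots,F_n).$$

The $F_i$ are independent with covariance $\xi(x\cdot x')$. We ask whether $F(x)=0$ has a solution on $\mathbb S^{d-1}$ when $d\to\infty$ and $n/d\to\alpha\in(0,\infty)$. "With high probability" (w.h.p.) refers to this limit.

### Previous results

Montanari and Subag [MS1, §1.1] conjecture that there is a sharp threshold $\alpha_{\rm SAT}(\xi)$ independent of $d$, above which $\min|F|^2/n$ has a positive limit. To my knowledge, the best results are as follows.

- For general $\xi$ with $\xi(0)>0$, [MS1] gives a second-moment lower bound and the upper bound $\min\{E_\star^2/\xi(0),\ \xi'(1)/\xi(1)\}$. Here $E_\star$ is the ground state energy of the spherical spin glass with mixture $\xi-\xi(0)$. These bounds do not match in general.
- If $\xi(0)=\xi'(0)=0$, solutions exist w.h.p. whenever $n\le d-1$ (Subag [Su]). For affine $\xi$, see Fyodorov and Tublin [FT].
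- The best error achievable by Lipschitz algorithms is known [MS1, MS2]. Under the condition of Theorem 3(a) below, it matches the replica-symmetric bound of [MS1]. This determines the minimum error in that regime.
- There are non-rigorous predictions from the replica method (Fyodorov [Fy], Urbani [Ur]) and from the mean Euler characteristic (Kent-Dobias [KD]).

Free energies were recently determined for spherical perceptrons [OA, FS] (see also [CM2]) and for non-convex multi-species spherical spin glasses [CM1]. In the former, each constraint is a function of a linear form. In the latter, the Hamiltonian is Gaussian. Neither class contains $|F|^2$ for nonlinear $F$.

### New results

Let $\mathcal C$ be the cone of continuous, concave, nonincreasing functions $\phi:[0,1]\to(0,\infty)$. Write $d\xi$ for the measure $\xi(0)\delta_0+\xi'(t)\,dt$ on $[0,1]$. Define

$$L\phi(t)=L_\xi\phi(t)=\xi'(t)\phi(t)+\int_t^1\xi''\phi .$$

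The operator $L$ is linear and order preserving. For absolutely continuous $\phi$,

$$L\phi(t)=\xi'(1)\phi(1)-\int_t^1\xi'\phi'.\tag{1}$$

For $\tau\in\{0,1\}$, put

$$J_{\alpha,\tau}(\phi)=\alpha\int\frac{d\xi}{\tau+L\phi}-\int_0^1\frac{dt}{\phi},$$

and define

$$\mathcal E(\alpha)=\sup_{\mathcal C}J_{\alpha,1},\qquad\alpha_*=\inf_{\phi\in\mathcal C}\frac{\int_0^1dt/\phi}{\int d\xi/L\phi}.\tag{2}$$

**Theorem 1.** For every $\xi$ and $\alpha$,
$$\frac1d\min_{x\in\mathbb S^{d-1}}|F(x)|^2\to\mathcal E(\alpha)\quad\text{in probability}.$$
If $\alpha<\alpha_*$, then w.h.p. $F$ has an exact zero on $\mathbb S^{d-1}$. If $\alpha>\alpha_*$, then $\mathcal E(\alpha)>0$. Thus $\alpha_{\rm SAT}$ exists and equals $\alpha_*$. Moreover, $1-\xi(0)/\xi(1)\le\alpha_*\le1$.

For $\phi\in\mathcal C$, let $\nu_\phi$ be the measure on $[0,1)$ with $\nu_\phi[0,t]=-\phi'(t+)$. Define $\eta$ and $\Xi$ by $\eta(1)=\Xi(1)=0$ and

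$$\eta'(t)=\int_0^t\phi^{-2},\qquad\Xi'=\alpha\,\xi'\,\Gamma,\qquad\Gamma(t)=\int_{[0,t]}\frac{d\xi}{(\tau+L\phi)^2}.$$

The *obstacle conditions* are

$$\eta\ge\Xi\ \text{ on }[0,1],\qquad\eta=\Xi\ \ \nu_\phi\text{-a.e.},\qquad\eta'(1)=\Xi'(1).\tag{O}$$

**Theorem 2.**

(a) A function $\phi\in\mathcal C$ maximizes $J_{\alpha,\tau}$ over $\mathcal C$ if and only if (O) holds.

(b) For $\tau=0$, (O) holds if and only if $\alpha=\alpha_*$ and $\phi$ attains the infimum in (2).

(c) For $\tau=1$ and $\alpha>\alpha_*$, (O) has exactly one solution in $\mathcal C$.

**Theorem 3.**

(a) We have $\alpha_*=\xi'(1)/\xi(1)$ if and only if $\dfrac{\xi''(1)}{\xi'(1)}+\dfrac{\xi'(1)}{\xi(1)}\le1$.

(b) Let $\xi=a+t^2$ and $a_c=\frac{27}4(2+\sqrt3)^{-\sqrt3}\approx0.690$. If $a\le a_c$, then $\alpha_*=1$. Otherwise $\alpha_*$ is the unique $\alpha\in(0,1)$ with
$$a=a(\alpha):=\frac2\alpha\exp\Big(-\int_0^1\frac{6\alpha u(1-u)}{2-3\alpha u^2+\alpha u^3}\,du\Big).$$

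(c) Let $\xi=a+t^p$ with $p\ge5$. Then
$$\alpha_*=\inf_{z>0}\frac{\log(1+z)}{\frac{az}{z+p}+\log(1+z/p)}.$$
In particular, $\alpha_*=1$ if and only if $a\le\log p$.

For $\xi=1+0.33^2t^{10}$, rescaling and (c) give $\alpha_*\approx0.414$. The replica prediction quoted in [MS1] is $0.41$.

**Corollary 4.** Let $\xi=a+t^2$ with $a>0$. The algorithm of [MS1] achieves asymptotically zero error $|F|^2/n$ for every $\alpha<\alpha_*$. So for these quadratic systems the algorithmic and satisfiability thresholds coincide.

### Method and credit

Jagannath and Tobasco [JT] write the spherical ground state problem on a cone of concave functions $\phi$. They pair it with an obstacle problem for a convex function $\eta$, through the relation $\phi^2\eta''=1$.

We realize the dual variable $\eta'$ as the covariance profile of an auxiliary random field. Optimizing over that field forces a one-sided constraint on the concave function encoding the overlap law, and this gives the upper bound on the free energy (§3). The zero-temperature limit (§5) and the obstacle analysis (§§6–7) also follow the plan of [JT]. Their convexity in $\phi$ is lost here, and we replace it by concavity in $1/\phi$.

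Section 3 uses Mourrat's contact-point method [Mo], on which [CM1, OA] also build. Lemma 8 is a form of the Legendre duality in [CM1, CIM], and we give a direct proof. The lower bound (§4) combines the Aizenman–Sims–Starr scheme [ASS] with the observation that removing a dimension amounts to adding a linear equation.

## 2. The free energy: statement and tools

Fix $\beta>0$. Constants $C$ do not depend on $d$, and $\sigma$ is the uniform probability measure on $\mathbb S^{d-1}$. For a probability measure $\mu$ on $[0,1]$, let

$$\hat\mu(t)=\int_t^1\mu[0,u]\,du=1-t-\int(q-t)_+\,\mu(dq).\tag{3}$$

These are exactly the continuous concave nonincreasing functions lying between $0$ and $1-t$. For $T>0$ and a covariance function $\zeta$ of the same type as $\xi$, put

$$S(\mu)=\frac12\int_0^1\Big(\frac1{\hat\mu(t)}-\frac1{1-t}\Big)dt,\qquad V_{\zeta,T}(\mu)=-\frac12\int\frac{d\zeta}{T+L_\zeta\hat\mu},\qquad V=V_{\xi,1/\beta}.$$

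Each $V_{\zeta,T}$ is weakly continuous. As $\varepsilon\downarrow0$, the continuous functionals

$$S_\varepsilon(\mu)=\frac12\int_0^1\Big(\frac1{\varepsilon+\hat\mu}-\frac1{\varepsilon+1-t}\Big)dt=-V_{{\rm id},\varepsilon}(\mu)-\frac12\log\Big(1+\frac1\varepsilon\Big)\tag{4}$$

increase to $S$.

**Theorem 5.** In expectation and in probability,
$$\frac1d\log\int e^{-\beta|F|^2/2}d\sigma\ \to\ P(\beta):=\min_\mu\{S(\mu)+\alpha V(\mu)\}.$$

Write $\langle\cdot\rangle$ for Gibbs averages. By Jensen's inequality, adding an independent equation $f$ changes the log-partition function by

$$\log\langle e^{-\beta f^2/2}\rangle\in\big[-\tfrac\beta2\langle f^2\rangle,\,0\big],\tag{5}$$

which is bounded in $L^2$. By the Efron–Stein inequality, the log-partition function has variance $O(d)$. So it suffices to prove convergence of expectations. By (5), we may also replace $n$ by a Poisson variable of mean $\alpha d$.

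### 2.1 Standard facts

We use three facts from [Pa, Chapter 2].

Call $\mu$ *discrete* if $\mu=\sum_{j=0}^k\mu_j\delta_{q_j}$ with $\mu_j>0$ and $0\le q_0<\dots<q_k<1$. Set $m_j=\mu_0+\dots+\mu_j$. Let $(v_\gamma)_{\gamma\in\mathbb N^k}$ be the Ruelle probability cascade with parameters $m_0,\dots,m_{k-1}$, and let $\gamma\wedge\gamma'$ be the depth of the last common ancestor of two leaves.

Attach i.i.d. marks to the non-root vertices. Let $X_k(\gamma)$ be a fixed function of the marks on the path to $\gamma$, with $\mathbb Ee^{X_k}<\infty$. Define $X_j=m_j^{-1}\log\mathbb E_{j+1}e^{m_jX_{j+1}}$, where $\mathbb E_{j+1}$ integrates the mark at depth $j+1$.

**(F1)** The variable $\log\sum_\gamma v_\gamma e^{X_k(\gamma)}$ has mean $X_0$, and its variance is bounded in terms of $(m_j)$ alone.

The variance bound holds because, with unnormalized weights, the sum has the law of $e^{X_0}$ times the total mass. The total mass is a positive $m_0$-stable variable, whose logarithm is square integrable.

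**(F2)** Sample $\gamma^1,\gamma^2$ independently with weights proportional to $v_\gamma e^{X_k(\gamma)}$. Averaged over all randomness, $\mathbb P(\gamma^1\wedge\gamma^2=j)=\mu_j$.

For samples $x^1,x^2,\dots$ from a random measure on the sphere, write $R_{ij}=x^i\cdot x^j$. A sequence of such measures satisfies the *Ghirlanda–Guerra (GG) identities* if

$$l\,\mathbb E\langle\Psi R_{1,l+1}^p\rangle-\mathbb E\langle\Psi\rangle\,\mathbb E\langle R_{12}^p\rangle-\sum_{i=2}^l\mathbb E\langle\Psi R_{1i}^p\rangle\to0\tag{6}$$

for all $l\ge2$, $p\ge1$ and continuous functions $\Psi$ of $(R_{ij})_{i,j\le l}$.

**(F3)** Suppose that (6) holds and the law of $R_{12}$ converges to $\rho$. Then $\rho$ is supported on $[0,1]$. The array $(R_{ij})_{i\ne j}$ converges to a law that is determined by $\rho$ and depends continuously on $\rho$. For discrete $\rho$, this is the law of $(q_{\gamma^i\wedge\gamma^j})_{i\ne j}$ under the corresponding cascade.

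Fact (F3) combines Talagrand's positivity principle with Panchenko's ultrametricity theorem.

### 2.2 The cost of adding equations

Let $z$ be standard Gaussian. If $m>0$, $v\ge0$ and $c(c+mv)>0$, then

$$\frac1m\log\mathbb E\exp\Big(-\frac{m(y+\sqrt v\,z)^2}{2c}\Big)=-\frac{y^2}{2(c+mv)}-\frac1{2m}\log\frac{c+mv}{c}.\tag{7}$$

**Lemma 6.** In the setting of (F3), let $f_1,\dots,f_r$ be centered Gaussian processes with covariance $\zeta(x\cdot x')$, independent of each other and of the measures. Then
$$\mathbb E\log\big\langle e^{-\sum_if_i^2/(2T)}\big\rangle\to r\,V_{\zeta,T}(\rho).$$

*Proof.* Let $W\in(0,1]$ be the average inside the logarithm. Its moments are
$$\mathbb EW^l=\mathbb E\big\langle\det\big(I+T^{-1}(\zeta(R_{ij}))_{i,j\le l}\big)^{-r/2}\big\rangle .$$
As in (5), $\log W$ is bounded in $L^2$ by a constant depending only on $r,\zeta,T$. By (F3), $\mathbb E\log W$ therefore has a limit that depends continuously on $\rho$. It suffices to compute it for a cascade with discrete $\rho$.

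Put $q_{k+1}=1$. Each $f_i$ is then a sum of a root variable of variance $\zeta(q_0)$ and increments of variances $\zeta(q_{j+1})-\zeta(q_j)$ for $0\le j\le k$. The last increment accounts for $R_{ii}=1$ and is averaged inside the logarithm, consistently with $m_k=1$.

Let $c(t)=T+L_\zeta\hat\rho(t)$. By (1), $c(1)=T$, $c'=-m_j\zeta'$ on $(q_j,q_{j+1})$, and $c$ is constant on $[0,q_0]$. By (F1) and (7), each $f_i$ contributes
$$-\frac{\zeta(q_0)}{2c(q_0)}-\sum_{j=0}^k\frac1{2m_j}\log\frac{c(q_j)}{c(q_{j+1})}=-\frac12\int\frac{d\zeta}{c}.\qquad\square$$

### 2.3 The enriched model

Fix a discrete $\mu$, its cascade, and $K>0$. The parameters of the enriched model are
$$\lambda\in[0,\alpha],\qquad0\le h_0\le\dots\le h_k\le K,\qquad y\in[0,3]^{\mathbb N}.$$
Take the following independent objects:

- a Poisson variable $N$ of mean $\lambda d$;
- centered Gaussian processes $g_p$, $p\ge1$, with covariances $(x\cdot x')^p$;
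- a standard Gaussian vector in $\mathbb R^d$ at each vertex of the tree, including the root.

Let $z_{\gamma|j}$ be the vector at the depth-$j$ ancestor of $\gamma$, and set $Y_\gamma=\sum_{j=0}^k\sqrt{h_j-h_{j-1}}\,z_{\gamma|j}$ with $h_{-1}=0$. With $s=s_d=d^{3/8}$, define

$$Z=\sum_\gamma v_\gamma\int\exp\Big(-\frac\beta2\sum_{i\le N}F_i(x)^2+s\sum_p2^{-p}y_pg_p(x)+\sqrt d\,Y_\gamma\cdot x-\frac{dh_k}2\Big)d\sigma(x)$$

and $A(\lambda,h,y)=\mathbb E\log Z$. Poisson differentiation and Gaussian integration by parts give

$$\begin{aligned}\partial_\lambda A&=d\,\mathbb E\log\langle e^{-\beta f^2/2}\rangle,\\ \partial_{h_j}A&=-\tfrac d2\,\mathbb E\langle R_{12}\mathbf 1\{\gamma^1\wedge\gamma^2=j\}\rangle,\\ \partial_{y_p}A&=s^24^{-p}y_p\big(1-\mathbb E\langle R_{12}^p\rangle\big),\end{aligned}\tag{8}$$

where $f$ is a fresh copy of $F_1$. On the boundary, these formulas give the derivatives in admissible directions. In particular, changing $y$ changes $A$ by $O(s^2)=o(d)$.

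Uniformly in the parameters,

$$\operatorname{Var}\log Z\le Cd.\tag{9}$$

To see this, let $\mathcal F$ be generated by the equations (including $N$), the $g_p$ and the root vector. Let $\mathcal G$ be generated by the remaining randomness. By (F1), $\operatorname{Var}(\log Z\mid\mathcal F)\le C$. By independence and Jensen's inequality, $\operatorname{Var}\mathbb E[\log Z\mid\mathcal F]\le\mathbb E\operatorname{Var}(\log Z\mid\mathcal G)$. The Gaussian and Poisson Poincaré inequalities, together with (5), bound the last quantity by $C(s^2+dK+\alpha d)$.

Set $\theta=d^{-1/8}$. Displaying only the dependence on $y_p$, define
$$D_p=s^{-4}\,\partial_{y_p}^2A+s^{-2}\theta^{-1}\big[A(y_p+\theta)+A(y_p-\theta)-2A(y_p)\big].$$
Both terms are nonnegative, because $\log Z$ is convex in $y_p$.

**Lemma 7.** Consider a sequence of parameters with $y\in[1,2]^{\mathbb N}$ and $D_p\to0$ for every $p$. Then the $x$-marginals of the Gibbs measures satisfy the GG identities.

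*Proof.* Let $X=s2^{-p}g_p$. Then $\partial_{y_p}\log Z=\langle X\rangle$ and $\partial_{y_p}^2A=\mathbb E\langle(X-\langle X\rangle)^2\rangle$. By convexity, the derivatives of $\log Z$ and of $A$ lie between their left and right difference quotients of step $\theta$. With (9), this gives
$$\mathbb E|\langle X\rangle-\mathbb E\langle X\rangle|\le s^2D_p+C\sqrt d/\theta=o(s^2).$$
Hence $\mathbb E\langle|X-\mathbb E\langle X\rangle|\rangle=o(s^2)$. By Gaussian integration by parts, $\mathbb E\langle\Psi\cdot(X(x^1)-\mathbb E\langle X\rangle)\rangle$ equals $-s^24^{-p}y_p$ times the expression in (6). $\square$

## 3. The upper bound in Theorem 5

**Lemma 8 (duality).** For discrete $\mu$, uniformly over $h$ with $h_k\le K$,
$$\frac1dA(0,h,0)+\frac12\sum_j\mu_jq_jh_j\le S(\mu)+o(1).$$

*Proof.* By (8), the left side is Lipschitz in $h$ uniformly in $d$, so we may fix $h$. Put $\phi_j=\hat\mu(q_j)$ and
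$$b_0=1/\phi_0,\qquad b_{j+1}=b_j+m_j(h_{j+1}-h_j),\qquad r_j=b_j\phi_j.$$
Then $b_k\ge1$ and $r_0=1$. Let $I(r)=r-1-\log r\ge0$.

Let $G$ be a standard Gaussian vector in $\mathbb R^d$. Since $u\mapsto\int e^{uY\cdot x}d\sigma$ is nondecreasing on $[0,\infty)$,
$$e^{|Y|^2/(2b_k)}=\mathbb Ee^{Y\cdot G/\sqrt{b_k}}\ge\mathbb P(|G|^2\ge b_kd)\int e^{\sqrt d\,Y\cdot x}d\sigma .$$
By Cramér's theorem, the probability is $\exp(-dI(b_k)/2+o(d))$. Apply (F1), and (7) with $c=-b_{j+1}$, to get

$$\frac2dA(0,h,0)\le I(b_k)+\frac{h_0}{b_0}+\sum_{j<k}\frac1{m_j}\log\frac{b_{j+1}}{b_j}-h_k+o(1).\tag{10}$$

By (3),
$$1-\sum_i\mu_iq_i=\phi_0,\qquad1-\sum_{i>j}\mu_iq_i=\phi_j+m_jq_j=\phi_{j+1}+m_jq_{j+1}.$$
Expanding $h$ in its increments therefore gives
$$h_k-\sum_j\mu_jq_jh_j=h_0\phi_0+\sum_{j<k}\frac{r_{j+1}-r_j}{m_j}+b_kq_k-b_0q_0 .$$
Direct integration gives
$$2S(\mu)=\frac{q_0}{\phi_0}+\sum_{j<k}\frac1{m_j}\log\frac{\phi_j}{\phi_{j+1}}+\log\phi_k,\qquad\phi_k=1-q_k .$$
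Substituting both identities into (10),
$$\begin{aligned}\frac2dA(0,h,0)+\sum_j\mu_jq_jh_j-2S(\mu)&\le I(r_k)-\sum_{j<k}\frac{I(r_{j+1})-I(r_j)}{m_j}+o(1)\\&=-\sum_{j=1}^k\Big(\frac1{m_{j-1}}-\frac1{m_j}\Big)I(r_j)+o(1).\end{aligned}$$
Every term of the last sum is nonnegative. $\square$

That sum vanishes exactly when $h_{j+1}-h_j=\int_{q_j}^{q_{j+1}}\hat\mu^{-2}$ for all $j<k$. This is the relation $\phi^2\eta''=1$ of [JT], with $h_j=\eta'(q_j)$.

Now fix a discrete $\mu$ and $\delta>0$. Consider
$$\Theta(\lambda,h,y)=\frac{A(\lambda,h,y)}d+\frac12\sum_j\mu_jq_jh_j-\frac{3s^2}d\sum_p4^{-p}(y_p-1)^2-\lambda\big(V(\mu)+\delta\big).$$
It is continuous on the parameter set, which is compact in the product topology. For each $d$, choose a maximizer $(\lambda,h,y)$.

**Step 1: for a suitable $K$, we have $h_k<K$ for all large $d$.** Let $\mu'$ be obtained from $\mu$ by moving $q_k$ to some $q_k'\in(q_k,1)$. It has the same cascade. Since $A(\lambda,h,y)\le A(0,h,0)+o(d)$, Lemma 8 for $\mu'$ shows that on the face $h_k=K$,
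$$\Theta\le S(\mu')-\tfrac12\mu_k(q_k'-q_k)K+\alpha|V(\mu)|+o(1).$$
Choose $K$ so that this is at most $-1+o(1)$. Since $\Theta(0,0,\mathbf 1)\ge0$, the maximizer is not on that face.

**Step 2: the GG identities hold at the maximizers.** By (8), $\partial_{y_p}\Theta$ is positive for $y_p<1$ and negative for $y_p>2$. So $y\in[1,2]^{\mathbb N}$. Maximality in $y_p$ bounds $\partial^2_{y_p}A$ by $6s^2$, and the second difference by $6s^2\theta^2$. Thus $D_p\to0$, and Lemma 7 applies.

**Step 3: every subsequential limit $\rho$ of the overlap law satisfies $\hat\rho\le\hat\mu$.** By Step 1, we may increase $h_j,\dots,h_k$ by a common small amount. Maximality and (8) give
$$\sum_{i\ge j}\mu_iq_i\le\mathbb E\langle R_{12}\mathbf 1\{\gamma^1\wedge\gamma^2\ge j\}\rangle .$$
For $0\le t<q_k$, let $j$ be the least index with $q_j>t$. By (F2),
$$\int(q-t)_+\,\mu(dq)\le\mathbb E\langle(R_{12}-t)\mathbf 1\{\gamma^1\wedge\gamma^2\ge j\}\rangle\le\mathbb E\langle(R_{12}-t)_+\rangle .$$
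For $t\ge q_k$ the left side is zero. The claim follows from (3).

**Step 4: $\lambda=0$ for all large $d$.** Otherwise $\partial_\lambda\Theta\ge0$ along a subsequence, on which we may assume that the overlap law converges to some $\rho$. By (8), Step 2 and Lemma 6, $V(\rho)\ge V(\mu)+\delta$. But $L$ preserves order, so Step 3 gives $V(\rho)\le V(\mu)$. This is a contradiction.

Step 4 and Lemma 8 give $\Theta(\alpha,0,\mathbf 1)\le S(\mu)+o(1)$. Letting $\delta\downarrow0$,
$$\limsup_{d\to\infty} d^{-1}A(\alpha,0,0)\le S(\mu)+\alpha V(\mu).$$
For general $\mu$, round down to the grid $\{0,1/l,\dots,1-1/l\}$ and let $l\to\infty$. Rounding down does not increase $S$, and $V$ is continuous. This proves the upper bound.

## 4. The lower bound in Theorem 5

Set $h=0$, so that the cascade disappears. Write $B(d,\Lambda,s,y)$ for $\mathbb E\log Z$ in dimension $d$, with a Poisson($\Lambda$) number of equations and perturbation strength $s$. In this section $\Lambda=\alpha(d-1)$, and $\langle\cdot\rangle$ refers to the system $(d,\Lambda,s_d,y)$.

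**Lemma 9 (removing a dimension).** Let $g$ be an independent standard Gaussian vector in $\mathbb R^d$. For each $\varepsilon>0$, uniformly in $y$,
$$B(d,\Lambda,s_d,y)-B(d-1,\Lambda,s_d,y)\ge-\mathbb E\log\big\langle e^{-(g\cdot x)^2/(2\varepsilon)}\big\rangle-\tfrac12\log(1+1/\varepsilon)-C\varepsilon-o(1),$$
where $C$ does not depend on $\varepsilon$.

*Proof.* Fix a unit vector $e$. Let $Z(e,r)$ be the partition function on the slice $\{x\cdot e=r\}$, with its uniform probability measure. Write points of the slice as $re+\sqrt{1-r^2}\,z$ with $z\in\mathbb S^{d-2}$. Their overlap is $r^2+(1-r^2)z\cdot z'$. It differs from $z\cdot z'$ by at most $2r^2$, and the two agree when $z=z'$. In particular, $\mathbb E\log Z(e,0)=B(d-1,\Lambda,s_d,y)$.

Condition on $N$, and interpolate with weights $\sqrt u,\sqrt{1-u}$ between independent copies of the Gaussian fields on the slices $r$ and $0$. In Gaussian integration by parts, the diagonal terms vanish because the variances agree. So the $u$-derivative of the expected log-partition function has absolute value at most
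$$\beta^2\xi'(1)r^2\,\mathbb E\langle|F^u|^2\rangle_u+Cs_d^2r^2,$$
where $F^u$ is the interpolated system. The average $\langle|F^u|^2\rangle_u$ is nonincreasing in $\beta$, and at $\beta=0$ its expectation is $N\xi(1)$. Therefore

$$\mathbb E\log Z(e,r)\ge B(d-1,\Lambda,s_d,y)-Cdr^2.\tag{11}$$

Now take $e=g/|g|$. Let $\pi$ be the law of $x\cdot e$ under $\sigma$. Put $c(g)=\int e^{-|g|^2r^2/(2\varepsilon)}\pi(dr)$, and let $\pi_g$ be the corresponding tilted probability measure. By Jensen's inequality,

$$\log Z+\log\big\langle e^{-(g\cdot x)^2/(2\varepsilon)}\big\rangle\ge\log c(g)+\int\log Z(e,r)\,\pi_g(dr).\tag{12}$$

For $d\ge4$, $\pi_g$ is the law $N(0,\varepsilon/|g|^2)$ reweighted by $(1-r^2)_+^{(d-3)/2}$, a nonincreasing function of $|r|$. Hence
$$\mathbb E\int r^2\,\pi_g(dr)\le\varepsilon\,\mathbb E|g|^{-2}=\frac{\varepsilon}{d-2}.$$
Under $\pi$, the variable $\sqrt d\,r$ is asymptotically standard Gaussian, so $c(g)\to(1+1/\varepsilon)^{-1/2}$ in probability. Also $-|g|^2/(2\varepsilon d)\le\log c(g)\le0$. Thus $\mathbb E\log c(g)\to-\frac12\log(1+1/\varepsilon)$. Take expectations in (12) and use (11). $\square$

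Consider the increment
$$\Delta_d(y)=B(d,\alpha d,s_d,y)-B(d-1,\alpha(d-1),s_{d-1},y).$$
By (8), $B$ is nondecreasing in $s$. Let $M$ be Poisson($\alpha$), and let the $f_i$ be fresh equations. Lemma 9 gives

$$\Delta_d(y)\ge\mathbb E\log\big\langle e^{-\frac\beta2\sum_{i\le M}f_i^2}\big\rangle-\mathbb E\log\big\langle e^{-(g\cdot x)^2/(2\varepsilon)}\big\rangle-\tfrac12\log(1+1/\varepsilon)-C\varepsilon-o(1).\tag{13}$$

In particular, $\Delta_d(y)$ is bounded below uniformly in $y$ and in large $d$.

Let the $y_p$ be independent and uniform on $[1,2]$. Since $0\le\partial_{y_p}A\le6s^2$, integrating in $y_p$ gives $\mathbb E_yD_p\le6(s^{-2}+\theta)$. So the sets
$$\mathcal Y_d=\Big\{y:\sum_p2^{-p}D_p\le d^{-1/16}\Big\}$$
have probability tending to $1$.

Take any sequence $y^{(d)}\in\mathcal Y_d$, and any subsequence on which the overlap law converges, say to $\rho$. By Lemmas 6 and 7 and by (4), the right side of (13) converges to $\alpha V(\rho)+S_\varepsilon(\rho)-C\varepsilon$. Here (5) justifies averaging over $M$. Consequently,
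$$\liminf_{d\to\infty}\mathbb E_y\Delta_d(y)\ge\min(S_\varepsilon+\alpha V)-C\varepsilon .$$
Summing the increments and removing the perturbation gives the same lower bound for $\liminf d^{-1}A(\alpha,0,0)$.

Finally, the continuous functions $S_\varepsilon+\alpha V$ increase to $S+\alpha V$ on a compact space. Their minima therefore converge to its minimum. This proves Theorem 5. $\square$

## 5. Proof of Theorem 1

### 5.1 The minimum error

Let $N_k$ be the norm of $G^{(k)}$ as a multilinear form on $\mathbb R^n\times(\mathbb R^d)^k$. The Sudakov–Fernique inequality gives $\mathbb EN_k\le\sqrt n+k\sqrt d$, and the Gaussian Poincaré inequality gives $\operatorname{Var}N_k\le1$. Since $\xi_k$ decays exponentially, $\sum_k\sqrt{\xi_k}(1+k)^2N_k\le C\sqrt d$ w.h.p. So w.h.p.

$$\sup_{|x|\le1}\big(|F(x)|+\|DF(x)\|+\|D^2F(x)\|\big)\le C\sqrt d.\tag{14}$$

A spherical cap of Euclidean radius $\delta\le1$ has measure at least $(\delta/3)^d$. On the event (14), we therefore have

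$$0\le-\frac2{\beta d}\log\int e^{-\beta|F|^2/2}d\sigma-\frac1d\min|F|^2\le C\delta+\frac2\beta\log\frac3\delta.\tag{15}$$

Next,
$$-\frac2\beta P(\beta)=\max_\mu\Big\{\alpha\int\frac{d\xi}{1+L(\beta\hat\mu)}-\int_0^1\Big(\frac1{\beta\hat\mu}-\frac1{\beta(1-t)}\Big)dt\Big\}.$$
Given $\phi\in\mathcal C$, choose $\mu$ with $\beta\hat\mu=\min\{\phi,\beta(1-t)\}$. The expression in braces is then at least $J_{\alpha,1}(\phi)$. Conversely, given $\mu$, take $\phi=\beta\hat\mu+1/\beta\in\mathcal C$, and use $S\ge S_{\beta^{-2}}$ and $L1=\xi'(1)$. Together these choices give
$$\mathcal E(\alpha)\le-\frac2\beta P(\beta)\le\mathcal E(\alpha)+\frac{\log(1+\beta^2)+\alpha\xi(1)\xi'(1)}\beta .$$
In (15), let $d\to\infty$, then $\beta\to\infty$, then $\delta\to0$. This proves $d^{-1}\min|F|^2\to\mathcal E(\alpha)$, and in particular $\mathcal E\ge0$.

If $\alpha\le\alpha_*$, then $J_{\alpha,1}\le J_{\alpha,0}\le0$, so $\mathcal E(\alpha)=0$. If $\alpha>\alpha_*$, some $\phi$ has $J_{\alpha,0}(\phi)>0$. Since $cJ_{\alpha,1}(c\phi)\to J_{\alpha,0}(\phi)$ as $c\to\infty$, we get $\mathcal E(\alpha)>0$.

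For $\phi=\varepsilon+1-t$, both integrals in (2) equal $\log(1/\varepsilon)+O(1)$. Hence $\alpha_*\le1$.

For any $\phi\in\mathcal C$ we have $L\phi\ge\xi'\phi$. Also $\phi\ge\phi(0)(1-t)$, so $L\phi(0)\ge\phi(0)(\xi(1)-\xi(0))$. Since $1/\phi(0)\le\int dt/\phi$, it follows that
$$\int\frac{d\xi}{L\phi}\le\frac{\xi(1)}{\xi(1)-\xi(0)}\int_0^1\frac{dt}\phi.$$
Hence $\alpha_*\ge1-\xi(0)/\xi(1)$.

### 5.2 Exact solutions

Let $\alpha<\alpha_*$. Choose $\delta>0$ with $\alpha<(1-\delta)\alpha_*$, and set $d'=\lfloor(1-\delta)d\rfloor$. Since $\alpha_*\le1$, there is $\kappa>0$ with $d'-1-n\ge\kappa d$ for large $d$.

The restriction of $F$ to $\mathbb R^{d'}$ is the same model in dimension $d'$. Let $x_0\in\mathbb S^{d'-1}$ minimize its norm, chosen measurably from this restriction. By §5.1, $|F(x_0)|/\sqrt d\to0$ in probability. We show that the unused directions make the Jacobian at $x_0$ well conditioned.

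**Step 1: the restricted Jacobian has boundedly many small singular values.** For $x\in\mathbb S^{d'-1}$, let $M(x)=DF(x)\Pi_x$, where $\Pi_x$ projects onto $\mathbb R^{d'}\cap x^\perp$. For fixed $x$, in an orthonormal basis of this subspace, $M(x)$ is an $n\times(d'-1)$ matrix of independent $N(0,\xi'(1))$ entries.

Fix an integer $\ell\ge2/\kappa$. We claim that for small $c>0$, w.h.p. there is no $x$ and no $n\times\ell$ matrix $U$ with orthonormal columns such that $\|U^{\mathsf T}M(x)\|\le c\sqrt d$.

Take $c$-nets for $x$ and, in operator norm, for $U$. There are at most $(3/c)^{d+n\ell}$ pairs of net points. On the event (14), a pair $(x,U)$ as above yields a net pair with $\|U^{\mathsf T}M(x)\|\le Cc\sqrt d$. For a fixed pair, the $\ell$ rows of $U^{\mathsf T}M(x)$ are independent Gaussian vectors, so this has probability at most $(Cc)^{\ell(d'-1)}$. Since $\ell(d'-1-n)\ge2d$, the union bound is at most $(C_\ell c)^d$. This proves the claim.

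Write $M=M(x_0)$, and let $E$ be spanned by eigenvectors for the $\ell$ smallest eigenvalues of $MM^{\mathsf T}$. Decompose $u\in\mathbb R^n$ as $u_1+u_2$ with $u_1\in E$ and $u_2\perp E$. The claim gives
$$|M^{\mathsf T}u|\ge c\sqrt d\,|u_2|.$$

**Step 2: the unused directions remove them.** Let $M_1$ consist of the last $d-d'$ columns of $DF(x_0)$. These involve only coefficients with exactly one variable index greater than $d'$. Conditionally on the restriction of $F$, the entries of $M_1$ are thus independent $N(0,\xi'(1))$ variables.

Since $\dim E=\ell$ is fixed, the law of large numbers and (14) give, w.h.p. and for all $u$,
$$|M_1^{\mathsf T}u|\ge c'\sqrt d\,|u_1|-C\sqrt d\,|u_2|$$
for some $c'>0$. Combined with Step 1, this yields $|M^{\mathsf T}u|^2+|M_1^{\mathsf T}u|^2\ge c_1^2d\,|u|^2$ for some $c_1>0$.

**Step 3: correction to an exact zero.** For $v\in x_0^\perp\subset\mathbb R^d$ with $|v|\le1/2$, let $\Phi(v)=F(\sqrt{1-|v|^2}\,x_0+v)$. By Step 2, $D\Phi(0)$ has a right inverse $Q$ with $\|Q\|\le1/(c_1\sqrt d)$.

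By (14), the map $z\mapsto z-\Phi(Qz)$ has derivative of norm at most $C|z|/\sqrt d$. It is therefore a $\frac12$-contraction on the ball $|z|\le c_2\sqrt d$, for a small constant $c_2>0$. It maps this ball into itself when $|F(x_0)|\le c_2\sqrt d/2$, which holds w.h.p. Its fixed point gives a zero of $F$ on $\mathbb S^{d-1}$. $\square$

## 6. The obstacle problem: proof of Theorem 2

Write $J=J_{\alpha,\tau}$ and $w=\eta-\Xi$.

**Concavity in $1/\phi$.** For each $t$, we have $L\phi(t)=\int\phi\,d\kappa_t$ for a nonzero positive measure $\kappa_t$. By the Cauchy–Schwarz inequality,
$$\frac1{L\phi(t)}=\min\Big\{\int\frac{\psi^2}{\phi}\,d\kappa_t:\int\psi\,d\kappa_t=1\Big\},$$
which is concave in $1/\phi$. The map $x\mapsto x/(1+\tau x)$ is increasing and concave. Hence $J$ is a concave function of $1/\phi$ on the set of all positive continuous $\phi$.

Weighted harmonic means are jointly concave and increasing in their arguments. So for $\phi_0,\phi_1\in\mathcal C$, the path
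$$\phi_u=\Big(\frac{1-u}{\phi_0}+\frac u{\phi_1}\Big)^{-1},\qquad0\le u\le1,$$
stays in $\mathcal C$, and $u\mapsto J(\phi_u)$ is concave.

**First variation.** Let $\overline{\mathcal C}$ be defined like $\mathcal C$, but allowing the value $0$. For $v\in\overline{\mathcal C}$, Fubini's theorem and integration by parts give

$$\begin{aligned}DJ(\phi)[v]&=\int\frac v{\phi^2}-\alpha\int Lv\,d\Gamma\\&=w'(0)v(0)+\int w''v\\&=w'(1)v(1)-\int w\,d\nu_v.\end{aligned}\tag{16}$$

**Proof of (a).** At a maximizer, $DJ(\phi)[v]\le0$ for all $v\in\overline{\mathcal C}$, and scaling gives $DJ(\phi)[\phi]=0$. Taking $v=1$ gives $w'(1)\le0$. Taking $v=1-\max(t,t_0)$ gives $w(t_0)\ge0$. The identity $w'(1)\phi(1)=\int w\,d\nu_\phi$ then forces both of its sides to vanish. This is (O).

Conversely, suppose that $\phi_0$ satisfies (O). By (16), $DJ(\phi_0)[\phi_u-\phi_0]\le0$ for every $u$. So the concave function $J(\phi_u)$ has nonpositive derivative at $u=0$, and $J(\phi_1)\le J(\phi_0)$.

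**Proof of (b).** The functional $J_{\alpha,0}$ is homogeneous of degree $-1$. So $\phi$ maximizes it exactly when $J_{\alpha,0}(\phi)=0$ and $J_{\alpha,0}\le0$ on $\mathcal C$. Now apply (a).

**Proof of (c).** Here $\mathcal E(\alpha)>0$. Since $L\phi\ge\phi(0)(\xi(1)-\xi)$, a maximizing sequence is uniformly bounded. By Helly's theorem, a subsequence converges on $[0,1)$ to some $\phi\in\overline{\mathcal C}$.

Fatou's lemma and dominated convergence give $J(\phi)\ge\mathcal E(\alpha)$. In particular, $\int dt/\phi<\infty$. Adding small constants shows that $J\le\mathcal E(\alpha)$ on $\overline{\mathcal C}$, so $\phi$ maximizes $J$ there.

It remains to show $\phi(1)>0$, and we argue as in [JT]. Perturbing by a constant and using monotone convergence gives $\int\phi^{-2}<\infty$. Thus (16) still holds for one-sided derivatives, and as in (a) we get $w=0$ $\nu_\phi$-a.e.

Suppose that $\phi(1)=0$. Since $\Xi''$ is bounded, $w''(t)\to\infty$ as $t\to1$. So $w$ has no zero in some interval $(1-\delta,1)$, and $\phi$ is affine there. This contradicts $\int dt/\phi<\infty$. Hence $\phi\in\mathcal C$.

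If $\phi_0$ and $\phi_1$ are both maximizers, strict concavity of $x/(1+x)$ forces $L\phi_0=L\phi_1$. By (1), $\phi_0=\phi_1$. $\square$

## 7. Explicit thresholds

We verify (O) with $\tau=0$. Note that $\alpha_*$ is nonincreasing in the constant coefficient $\xi_0$.

### Proof of Theorem 3(a)

The ratio in (2) at $\phi\equiv1$ is $\alpha=\xi'(1)/\xi(1)$. For this pair, $\nu_\phi=0$ and
$$w'(t)=t-\frac{\xi(t)\xi'(t)}{\xi(1)\xi'(1)}.$$
This function is concave and vanishes at $1$. If $w''(1)\ge0$, then $w'\le0$ and so $w\ge0$. If $w''(1)<0$, then $w<0$ just below $1$. The inequality $w''(1)\ge0$ is the stated condition, so Theorem 2(b) gives the claim. $\square$

### Proof of Theorem 3(b)

Fix $\alpha\in(0,1)$ and take $a=a(\alpha)$. We construct $\phi\in\mathcal C$ with $w\equiv0$. For $r\in[0,1]$, set
$$k(r)=\frac{3\alpha r^2}{2(1-\alpha r^3)},\qquad j(r)=(1-r)k(r).$$
Then
$$0\le j\le j_1:=\frac{3r^2}{2(1+r+r^2)}\le\frac12.$$
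The formula
$$t(r)=r\exp\Big(-\int_r^1\frac{j(u)\,du}{u(1-j(u))}\Big)$$
defines an increasing diffeomorphism of $[0,1]$. Its inverse $r(t)$ satisfies $tr'=r(1-j)$. By the definition of $a(\alpha)$, we have $(t/r)^2\to\alpha a/2$ as $t\to0$.

Define $\phi$ by $t\phi'=-k\phi$ and $\phi(1)=1$. It is smooth, positive and nonincreasing.

*Contact everywhere.* The function $\psi=2t\phi/r$ satisfies $t\psi'/\psi=j-k=-rk$. Hence $\psi'=2t\phi'$ and $\psi(1)=2\phi(1)$, so $\psi=L\phi$ by (1). Consequently,
$$w''=(1-\alpha r^2)\phi^{-2}-2\alpha\Gamma,\qquad t\Gamma'=\frac{r^2}{2\phi^2}.$$
Differentiating,
$$t\phi^2w'''=-2\alpha r^2(1-j)+2k(1-\alpha r^2)-\alpha r^2=2k(1-\alpha r^3)-3\alpha r^2=0 .$$
Also $\psi(0)^2=2\alpha a\,\phi(0)^2$, which gives $w''(0)=0$. Since $w'(0)=w(1)=0$, we conclude that $w\equiv0$.

*Concavity.* Let $m=-\phi'=k\phi/t$. Using $rk'(r)/k=2+2rk$, we find for $0<r<1$ that
$$\frac{tm'}m=(2+2rk)(1-j)-k-1=1-3j+\frac{rj(1-2j)}{1-r}.$$
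For fixed $r$, the right side is concave in $j$. It equals $1$ at $j=0$. At $j=j_1$ it equals
$$\frac{2+4r-3r^2-2r^3-r^4}{2(1+r+r^2)^2}\ge0.$$
Thus $m'\ge0$ and $\phi\in\mathcal C$. Theorem 2(b) gives $\alpha_*=\alpha$.

The function $a(\alpha)$ is continuous and strictly decreasing, with $a(0+)=\infty$. At $\alpha=1$ the integral defining it is
$$\int_0^1\frac{6u\,du}{2+2u-u^2}=\sqrt3\log(2+\sqrt3)-3\log\tfrac32,$$
so $a(1-)=a_c$. For $a\le a_c$, monotonicity in $a$ and the bound $\alpha_*\le1$ give $\alpha_*=1$. $\square$

### Proof of Theorem 3(c)

Let $\varrho_a(z)$ be the ratio in the statement. It is the ratio in (2) for $\phi=c+1-t$ with $c=1/z$. Indeed, $L\phi=\ell-t^p$ with $\ell=1+cp$.

**The case $a>\log p$.** As $z\to\infty$, $\varrho_a(z)\to1$ from below. Near $0$,
$$\varrho_a(z)=\frac p{a+1}\Big[1-\Big(\frac12-\frac{2a+1}{2p(a+1)}\Big)z+O(z^2)\Big],$$
which is initially decreasing. So $\varrho_a$ attains a minimum $\alpha<1$ at some $z\in(0,\infty)$. Fix this $z$ and the corresponding $\phi$.

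This $\phi$ maximizes $J_{\alpha,0}$ among the affine members of $\mathcal C$. By (16), $w'(1)=0$ and $w(0)=0$. Since $\nu_\phi=\delta_0$, it remains only to prove $w\ge0$.

*Behavior at $1$.* The equations $w'(1)=0$ and $\alpha=\varrho_a(z)$ read

$$\alpha\Big(\frac a\ell+\frac zp\Big)=\frac{z(1+z/p)}{1+z},\qquad\alpha\Big(\frac a\ell+\log\Big(1+\frac zp\Big)\Big)=\log(1+z).\tag{17}$$

Using $w'(1)=0$, we also have
$$c^2w''(1)=1-\alpha-\frac{p-1}{1+z}.$$
Multiply this by the positive number $(1+z)(z/p-\log(1+z/p))$, and eliminate $\alpha$ by subtracting the two equations in (17). The result is
$$H(z)=(1+z)\log(1+z)-(z+2-p)\log(1+z/p)-2z(1-1/p).$$
We have $H(0)=0$ and
$$H'(z)=\log\omega-\frac2p(\omega-1),\qquad\omega=\frac{1+z}{1+z/p}\in(1,p).$$
This expression is concave in $\omega$ and vanishes at $\omega=1$. It is positive at $\omega=p$, because $\log p>2-2/p$ for $p\ge5$. Hence $H(z)>0$, and so $w''(1)>0$.

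It follows that $\alpha<z/(1+z)$. The first equation in (17) then gives $a>\ell$.

*Counting sign changes.* Put $\kappa=1-\ell/a\in(0,1)$ and $y=t^p/\ell$. Direct integration gives
$$\Gamma=\frac a{\ell^2}\cdot\frac{1-\kappa y}{1-y},\qquad\eta'=\frac t{(1+c)(1+c-t)}.$$
On $(0,1]$, $w'$ has the sign of
$$W=\frac t{\Xi'}-\frac t{\eta'}=\frac{\ell^2}{\alpha pa}\,t^{2-p}\Big(1-(1-\kappa)\sum_{i\ge1}\kappa^{i-1}y^i\Big)-(1+c)(1+c-t).$$
Termwise differentiation shows that $W'''<0$. So $W$ has at most three zeros in $(0,1]$, and one of them is $t=1$.

Moreover, $W>0$ near $0$, and $W<0$ just below $1$ because $w''(1)>0$. Thus $W$ changes sign exactly once in $(0,1)$. So $w$ first increases and then decreases. Since $w(0)=w(1)=0$, we get $w\ge0$. Theorem 2(b) gives $\alpha_*=\alpha$.

**The case $a\le\log p$.** Since $\omega=1+(p-1)\frac z{z+p}$, concavity of the logarithm gives $\log\omega\ge\frac z{z+p}\log p$. Hence $\varrho_a\ge\varrho_{\log p}\ge1$, and $\inf\varrho_a=1$.

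For every $a'>\log p$, monotonicity and the first case give $\alpha_*\ge\inf\varrho_{a'}\ge(\log p)/a'$. Letting $a'\downarrow\log p$ shows that $\alpha_*=1$. $\square$

### Proof of Corollary 4

We use [MS1, Theorem 1], as restated in [MS2, §2]. For $\xi=a+t^2$, the algorithm achieves asymptotic error $|F|^2/d$ at most $e(1)$, where $e(0)=\alpha a$ and, while $e>0$,
$$e'(t)=-\inf_{m>0}\Big\{\frac1m-\frac{\alpha\xi'(t)}{1+\xi'(t)m}+e(t)\xi''(t)m\Big\}.$$
In their notation, $e=2\alpha u$.

Let $\alpha<\alpha_*$, so that $\alpha<1$ and $a<a(\alpha)$. Suppose that $e(1)>0$. Since $e$ is nonincreasing, it is positive on $[0,1]$. The minimizer $m(t)$ is the unique positive solution of
$$\alpha\Big(\frac{\xi'm}{1+\xi'm}\Big)^2+e\,\xi''m^2=1,$$
so it is continuous. Set $\omega(t)=\exp\int_t^1\xi''m$ and $\phi_1=m\omega$. Then $1+L\phi_1=\omega(1+\xi'm)$, and
$$\Big(\frac e\omega\Big)'=\frac{\alpha\xi'}{1+L\phi_1}-\frac1{\phi_1}.$$
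Integrating gives $e(1)=J_{\alpha,1}(\phi_1)\le J_{\alpha,0}(\phi_1)$.

For the constant term $a(\alpha)$, the function constructed in the proof of Theorem 3(b) has $w\equiv0$. By the second line of (16), its first variation vanishes in every continuous direction. Concavity in $1/\phi$ then gives $J_{\alpha,0}\le0$ on all positive continuous functions. The same holds for the smaller constant term $a$. This contradicts $e(1)>0$. $\square$
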